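\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{thmA}{Theorem A$'$}
\newtheorem*{thmB}{Theorem B$'$}
\newenvironment{claimproof}{\par\noindent\textit{Proof of the claim:} }{\hfill$\blacksquare$\medskip}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbf{R}}

\title{A two-dimensional affine building with a lattice and a non-discrete automorphism group is Bruhat--Tits}
\author{Claude}
\date{Autonomous unpublished manuscript}

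\begin{document}
\maketitle

\begin{abstract}
Let $\Delta$ be a locally finite thick building of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$. We prove that if $\Delta$ admits a lattice, uniform or not, then $\Delta$ is Bruhat--Tits or $\Aut(\Delta)$ is discrete. This answers a question of Steger. The same alternative holds when the type-preserving automorphism group is cocompact and fixes no vertex at infinity, a restriction which cannot be removed. In type $\tilde A_2$, cocompactness can be weakened to fullness of the limit set.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $\Delta$ is a locally finite thick affine building of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$. Its triangles are called \textbf{chambers} and its edges \textbf{panels}. Its building at infinity $\Delta^\infty$ is a generalized $m$-gon, with $m=3$, $4$ or $6$ respectively. One calls $\Delta$ \textbf{Bruhat--Tits} if $\Delta^\infty$ is Moufang, and \textbf{exotic} otherwise. By the work of Tits, these are the only irreducible types of dimension at least $2$ in which exotic buildings can occur \cite{We}.

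The group $\Aut(\Delta)$ is locally compact, and its type-preserving subgroup $\Aut(\Delta)^+$ is open and of finite index. A closed subgroup $G\le\Aut(\Delta)^+$ has \textbf{finite covolume} if it is unimodular and
\[\sum_{C}\frac1{\vol(G_C)}<\infty ,\]
where $\vol$ is a Haar measure and $C$ runs over representatives of the $G$-orbits of chambers. A \textbf{lattice} of $\Delta$ is a discrete subgroup of $\Aut(\Delta)$ whose type-preserving part has finite covolume.

According to \cite{Ra2}, Steger asked in 2007 whether an exotic $\tilde A_2$-building with a cocompact lattice must have a discrete automorphism group. The closest earlier results are the following.
\begin{enumerate}[(1)]
\item If $\Aut(\Delta)^+$ is \textbf{Weyl-transitive}, i.e.\ transitive on the ordered pairs of chambers at each given Weyl distance, then $\Delta$ is Bruhat--Tits. This is due to Van Maldeghem and Van Steen \cite{VMVS} in type $\tilde A_2$, and to Caprace and Monod \cite[Corollary~E]{CM} in general; see also \cite[Corollary~B]{Ra1}. (These results are stated for strong transitivity, which for closed groups follows from Weyl-transitivity by compactness.)
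\item Radu \cite[Theorems~A and~B]{Ra2} proved that an exotic $\tilde A_2$-building has a discrete automorphism group in two situations. In the first, $\Aut(\Delta)^+$ is transitive on the panels of each type. In the second, $\Aut(\Delta)$ is unimodular and vertex-transitive, $\Aut(\Delta)^+$ is transitive on the vertices of each type, and the residues have prime order.
\item Van Maldeghem \cite[\S7]{VM} constructed exotic $\tilde A_2$-buildings whose automorphism group is non-discrete and vertex-transitive. These groups fix a vertex at infinity (see the introduction of \cite{Ra2}).
\end{enumerate}

Our main result answers Steger's question positively, in all three types and also for non-uniform lattices.

\begin{maintheorem}\label{A}
Suppose that $\Aut(\Delta)^+$ has finite covolume, which is the case if $\Delta$ admits a lattice. Then either:
\begin{enumerate}[(a)]
\item $\Delta$ is Bruhat--Tits; or
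\item $\Aut(\Delta)$ is discrete.
\end{enumerate}
\end{maintheorem}

Without unimodularity, the examples in (3) force a third alternative. No other is needed.

\begin{maintheorem}\label{B}
Suppose that $\Aut(\Delta)$ acts cocompactly on $\Delta$. Then either:
\begin{enumerate}[(a)]
\item $\Delta$ is Bruhat--Tits; or
\item $\Aut(\Delta)$ is discrete; or
\item $\Aut(\Delta)^+$ fixes a vertex of $\Delta^\infty$.
\end{enumerate}
\end{maintheorem}

Both results in (2) are special cases: panel-transitivity excludes (c) in Theorem~\ref{B}, and the second situation is covered by Theorem~\ref{A}. In type $\tilde A_2$ we can go further. A group has \textbf{full limit set} if its orbits in $\Delta$ accumulate at every point of the visual boundary.

\begin{maintheorem}\label{C}
If $\Delta$ has type $\tilde A_2$, the conclusion of Theorem~\ref{B} holds as soon as $\Aut(\Delta)$ has full limit set.
\end{maintheorem}

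We do not know whether Theorem~\ref{C} extends to the other two types. In the text we prove Theorems~A$'$ and~B$'$, which apply to closed subgroups of $\Aut(\Delta)^+$ and imply the three theorems above. Unlike the results of \cite{Ra2}, they come with no explicit radius at which discreteness can be tested.

\begin{maincorollary}\label{D}
Let $\Gamma$ be a lattice of an exotic building $\Delta$. Then $\Gamma$ has finite index in $\Aut(\Delta)$. If $\Gamma$ is cocompact, then any cocompact lattice of a building of one of the three types which is quasi-isometric to $\Gamma$ is abstractly commensurable with $\Gamma$.
\end{maincorollary}

The proof of Theorem~\ref{A} compares two estimates. If a group $G$ of finite covolume is not Weyl-transitive, we show that a vertex stabilizer has subexponential orbits along almost every singular ray. We also show that finitely many such rays control the action on large balls. On the other hand, if $G$ is non-discrete, the groups induced on balls grow exponentially. For Theorems~\ref{B} and~\ref{C} we construct elations, use them to produce a cocompact unimodular subgroup, and apply Theorem~A$'$.

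Several ideas come from earlier work. Combining recurrence along walls with projectivity groups goes back to Bader, Caprace and L\'ecureux \cite{BCL}, and was developed in all three types by L\'ecureux and Witzel \cite{LW}. The measure in \S\ref{s:random} is a prouniform measure in the sense of Bader, Furman and L\'ecureux, see \cite{LW}. Finding elations at the edge of a large fixed ball is an idea of \cite{VMVS,Ra2}. We also use the $\pi$-convergence of Papasoglu and Swenson \cite{PS} and a counting argument of Gleason \cite{Gl}.

\section{Preliminaries about walls and trees}

We refer to \cite{AB,BH,We} for standard facts. We use the complete apartment system and the CAT(0) metric, scaled so that chambers have diameter at most $1$ and consecutive parallel walls are at distance at most $1$. We fix a special vertex $o$ and a closed subgroup $G\le\Aut(\Delta)^+$. The pointwise stabilizer of a set $X$ is written $G_X$, and to \textbf{fix} a subset of $\Delta$ means to fix it pointwise. Balls are closed.

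The visual boundary of $\Delta$ is the geometric realization of $\Delta^\infty$. It carries the cone topology and the Tits metric $\angle$. The \textbf{type} of a boundary point is its image in the model chamber. The points $\xi$ of a given type form a compact set, on which $\xi\mapsto[x,\xi)\cap B(x,R)$ is locally constant for all $x$ and $R$. In particular opposition is an open condition. Chambers of $\Delta^\infty$ are topologized through their midpoints. We write $\xi(r)$ for the point of $[o,\xi)$ at distance $r$ from $o$.

\begin{lemma}[{Tits \cite[Theorem~4.1.1]{Ti}}]\label{l:tits}
A type-preserving automorphism of a thick generalized polygon which fixes an apartment, and all chambers adjacent to some chamber of that apartment, is trivial.
\end{lemma}

An apartment meets another apartment, or the fixed set of an element of $\Aut(\Delta)^+$, in an intersection of half-apartments. We will apply the next lemma to such sets. Put $\kappa=\cot(\pi/m)<2$.

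\begin{lemma}\label{l:trap}
Let $(t,s)$ be orthonormal coordinates on an apartment, with the $s$-axis parallel to a wall. Let $X$ be an intersection of half-apartments containing $\{t_0\}\times[s_1,s_2]$. Suppose that every half-apartment of the form $J\times\R$ containing $X$ contains $\{t\}\times\R$; this holds if $X$ meets that line. Then $X$ contains
\[\{t\}\times[\,s_1+\kappa|t-t_0|,\ s_2-\kappa|t-t_0|\,].\]
\end{lemma}

\begin{proof}
Any other half-apartment is given by an inequality $\lambda t+\nu s\le c$ with $|\lambda|\le\kappa|\nu|$. It contains $(t,s)$ as soon as it contains both points $(t_0,s\pm\kappa|t-t_0|)$.
\end{proof}

A \textbf{wall} is a geodesic line in the $1$-skeleton of $\Delta$. A \textbf{segment} is a subinterval of a wall bounded by two distinct vertices. As local geodesics are geodesic, two segments can be spliced along a common panel.

For a vertex $\eta$ of $\Delta^\infty$, let $T_\eta$ be the set of rays pointing to $\eta$, two rays being identified when they share a subray. We recall the following facts (see \cite{We,KW,LW}).
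\begin{itemize}
\item $T_\eta$ is a locally finite tree with valencies at least $3$ and edges of a common length at most $1$. Its ends are the chambers of $\Delta^\infty$ containing $\eta$. The natural map $\pr_\eta\colon\Delta\to T_\eta$ is $1$-Lipschitz. We put $|t|=d(\pr_\eta(o),t)$ for $t\in T_\eta$.
\item Let $\gamma$ be a wall with endpoints $\eta,\eta'$. The union of the lines parallel to $\gamma$ is a convex set $P(\gamma)=P(\eta,\eta')\cong T_\gamma\times\R$, which eventually contains every ray to $\eta$ or $\eta'$. The maps $\pr_\eta$ and $\pr_{\eta'}$ identify the tree $T_\gamma$ with $T_\eta$ and $T_{\eta'}$. The resulting isometry $T_\eta\to T_{\eta'}$ is a \textbf{perspectivity}.
\item The vertices of $T_\gamma$ are the walls parallel to $\gamma$, and its lines correspond to the apartments in $P(\gamma)$. The edges at a vertex correspond to the chambers on any given panel of that wall.
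\item The compositions of perspectivities leading from $T_\eta$ back to itself form the \textbf{projectivity group} $\Pi_\eta$. It is $2$-transitive on the ends of $T_\eta$ \cite{Kn}.
\end{itemize}

\begin{lemma}[{Burger--Mozes \cite[Lemma~3.1.1]{BM}}]\label{l:BM}
Let $E\le\Aut(T_\eta)$ be closed. The following are equivalent: $E$ is $2$-transitive on ends; $E$ is non-compact and transitive on ends; every vertex stabilizer in $E$ is transitive on ends.
\end{lemma}

By compactness, such a group maps any parametrized line $\lambda$ to any other one $\lambda'$, provided that $\lambda(0)$ and $\lambda'(0)$ are vertices an even number of edges apart. Applying the lemma to the closure of $\Pi_\eta$, we see that each $\Pi_\eta$-orbit of vertices comes within distance $1$ of every point.

Let $T_\gamma(R)$ be the ball of radius $R$ around the vertex $\gamma$ of $T_\gamma$. It is determined by a bounded part of $\gamma$.

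\begin{lemma}\label{l:local}
Let $\sigma=\gamma([s_1,s_2])$ be a segment of length at least $4R+2$. The subset $T_\gamma(R)\times[s_1+2R,s_2-2R]$ of $\Delta$, with its product decomposition, depends only on $\sigma$ and $R$, and not on the wall $\gamma\supseteq\sigma$.
\end{lemma}

\begin{proof}
Let $\gamma'\supseteq\sigma$ be another wall, parametrized in the same way on $\sigma$. For $t\in T_\gamma(R)$ put $I_t=[s_1+2d(\gamma,t),s_2-2d(\gamma,t)]$. We show that there is $t'\in T_{\gamma'}$ with $(t,s)=(t',s)$ for all $s\in I_t$. The lemma then follows by symmetry.

Suppose that this holds for a vertex $t$, and let $t_1\in T_\gamma(R)$ lie on an edge leaving $t$ away from $\gamma$. Since $I_t$ has length at least $2$, the strip over this edge contains a chamber $C$ with a panel in $\{t\}\times I_t$. Choose an apartment $A\subseteq P(\gamma)$ containing the strip, and an apartment $A'\subseteq P(\gamma')$ containing $C$ and the wall $t'$. By Lemma~\ref{l:trap}, $A\cap A'$ contains $\{t_1\}\times I_{t_1}$. This interval lies on a line $t_1'$ of $A'$ parallel to $t'$, with the same $s$-coordinates. Induction concludes.
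\end{proof}

We may therefore write $T_\sigma(R)$ for $T_\gamma(R)$. For $\sigma\subseteq\tau$ we have canonical, transitive identifications $T_\sigma(R)=T_\tau(R)$. If two walls share a ray to $\eta$, the identification through a long segment of that ray agrees with the one through $T_\eta$, as one sees by lengthening the segment.

\section{Groups of finite covolume}

In this section we prove the following. Its first alternative implies that $\Delta$ is Bruhat--Tits, by item (1) of the introduction.

\begin{thmA}
Let $G\le\Aut(\Delta)^+$ be closed and of finite covolume. Then either:
\begin{enumerate}[(a)]
\item $G$ is Weyl-transitive; or
\item $G$ is discrete.
\end{enumerate}
\end{thmA}

\subsection{From periodic walls to a dichotomy}

A wall is \textbf{periodic} if some element of $G$ acts on it as a non-trivial translation. We will see in Lemma~\ref{l:P} that finite covolume implies the condition
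\begin{equation}\tag{P}
\text{every segment lies in a periodic wall.}
\end{equation}
For a segment $\sigma$ of length at least $4R+2$, let $F_R(\sigma)$ be the finite group induced by $G_\sigma$ on $T_\sigma(R)$. If $\sigma\subseteq\tau$ then $F_R(\tau)\le F_R(\sigma)$. We call $\sigma$ \textbf{$R$-rigid} if $F_R(\sigma)$ is trivial, and \textbf{$R$-stable} if $F_R(\tau)=F_R(\sigma)$ for all $\tau\supseteq\sigma$. Every segment lies in an $R$-stable one. Extensions and $G$-translates of $R$-stable segments are $R$-stable.

\begin{lemma}\label{l:stable}
Assume \textup{(P)}, and let $\sigma$ have length at least $4R+2$. All $R$-stable segments $\tau\supseteq\sigma$ give the same subgroup $F_R(\tau)$ of $F_R(\sigma)$.
\end{lemma}

\begin{proof}
Let $\tau,\tau'\supseteq\sigma$ be $R$-stable, and let $\gamma\supseteq\tau$ and $\gamma'\supseteq\tau'$ be periodic walls. Orient $\sigma$. Then $\gamma$ contains a translate $\tau_-$ of $\tau$ before $\sigma$, and $\gamma'$ contains a translate $\tau_+$ of $\tau'$ after $\sigma$. Splicing along $\sigma$ gives a segment containing $\tau_-$, $\sigma$ and $\tau_+$. Two $R$-stable segments which lie in a common segment have the same group. So, as groups acting on $T_\sigma(R)$,
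\[F_R(\tau)=F_R(\tau_-)=F_R(\tau_+)=F_R(\tau').\qedhere\]
\end{proof}

\begin{proposition}\label{p:dich}
Assume \textup{(P)}. Then either $G$ is Weyl-transitive, or, for every $R$, every segment lies in an $R$-rigid segment.
\end{proposition}

\begin{proof}
Denote by $E_R(\sigma)$ the group given by Lemma~\ref{l:stable}. It does not change when $\sigma$ is extended. For $R\le R'$ the restriction $E_{R'}(\sigma)\to E_R(\sigma)$ is onto, because we can use a segment which is stable for both radii. For each wall $\gamma$, the inverse limit over $R$ is thus a group $E(\gamma)\le\Aut(T_\gamma)$ fixing the vertex $\gamma$. It has three properties.
\begin{enumerate}[(i)]
\item Every element of $E(\gamma)$ is induced by an element of $G_\gamma$. This follows by compactness, since $E_R(\sigma)\le F_R(\sigma)$ for all long $\sigma\subseteq\gamma$.
\item If $\gamma$ contains an $R$-stable segment for each $R$, then $E(\gamma)$ is the whole image of $G_\gamma$. Every segment lies in such a wall.
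\item If $\eta$ is an endpoint of $\gamma$, then $E(\gamma)$, viewed in $\Aut(T_\eta)$, depends only on the vertex of $T_\eta$ defined by $\gamma$.
\end{enumerate}
If all the groups $E(\gamma)$ are trivial, then $R$-stable segments are $R$-rigid and the second alternative holds. Assume from now on that some $E(\gamma)$ is non-trivial.

Let $E_\eta\le\Aut(T_\eta)$ be the closed group generated by the $E(\gamma)$, for all walls $\gamma$ ending at $\eta$. By (iii), it is already topologically generated by the groups of the walls in any one set $P(\eta,\eta')$. So every perspectivity carries $E_\eta$ to $E_{\eta'}$, and $\Pi_\eta$ normalizes $E_\eta$. Call $\eta$ \emph{good} if $E_\eta\ne1$. Two vertices of the same type have a common opposite, so goodness depends only on the type.

Let $M(\gamma)$ be the group of elements of $G$ which preserve $P(\gamma)=T_\gamma\times\R$ and act trivially on the factor $\R$. It acts properly on $T_\gamma$, so its image in $\Aut(T_\gamma)$ is closed. By (i) this image contains $E_\eta$, for each endpoint $\eta$ of $\gamma$.

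\begin{claim}\label{c:two}
If $\gamma$ has a good endpoint $\eta$, then $M(\gamma)$ is $2$-transitive on the ends of $T_\gamma$.
\end{claim}

\begin{claimproof}
The group $E_\eta$ is non-trivial and normalized by a $2$-transitive group, so it is transitive on ends. If it were compact, it would fix a point of $T_\eta$. It would then fix the convex hull of the $\Pi_\eta$-orbit of that point, which is all of $T_\eta$. Lemma~\ref{l:BM} now applies.
\end{claimproof}

\begin{claim}\label{c:good}
Every vertex of $\Delta^\infty$ is good.
\end{claim}

\begin{claimproof}
For $m=3$ opposite vertices have different types, and we are done. Let $m$ be even and let $A$ be an apartment. It has $m/2\ge2$ parallel classes of walls with good endpoints. For each of them, Claim~\ref{c:two} gives an element of $G$ acting on $A$ as a non-trivial translation perpendicular to these walls. These translations generate a subgroup of finite index in the translation lattice of the affine Weyl group. So for \emph{every} wall $\gamma$ of $A$, some element of $G$ translates $A$ perpendicularly to $\gamma$, and this element lies in $M(\gamma)$.

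Hence, for any wall $\gamma$, each of the uncountably many lines of $T_\gamma$ is the axis of an element of $M(\gamma)$. The image of $M(\gamma)$ in $\Aut(T_\gamma)$ is therefore uncountable. As $T_\gamma$ has countably many vertices, $G_\gamma$ acts non-trivially on $T_\gamma$. By (ii), every segment lies in a wall with $E(\gamma)\neq1$. So both types are good.
\end{claimproof}

Let $\alpha$ be a half-apartment, and let $D,D'$ be chambers outside $\alpha$ on a common panel of $\partial\alpha$. By the two claims, some element of $M(\partial\alpha)$ fixes $\alpha$ and maps $D$ to $D'$. By thickness, $G$ is then transitive on the chambers of each panel, hence on all chambers. Finally, let $D,D'$ be at the same Weyl distance from a chamber $C$, and join them to $C$ by minimal galleries of the same type. By induction on the length, we may assume that these galleries agree up to their penultimate chamber $D_0$. Taking for $\alpha$ a half-apartment which contains $C$ and $D_0$ and has the last panel in its boundary, we obtain an element of $G_C$ mapping $D$ to $D'$.
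\end{proof}

\subsection{Testing automorphisms on finitely many rays}

The next proposition involves no hypothesis on $G$.

\begin{proposition}\label{p:base}
Let $Z$ be a dense set of vertices of $\Delta^\infty$. There exist a finite set $Z_0\subseteq Z$ and $\theta>0$ with the following property. For all large $n$, every $g\in\Aut(\Delta)^+$ which fixes $B(o,15)$ and the points $\eta(n)$, $\eta\in Z_0$, fixes $B(o,\theta n)$.
\end{proposition}

\begin{proof}
\setcounter{claim}{0}
Let $V_\eta$ be the union of the sectors based at $o$ whose chamber at infinity contains $\eta$. In the parallel set of a wall containing $[o,\eta)$, we have
\[V_\eta=\{(t,s)\in T_\eta\times\R : s\ge\kappa|t|\}.\]
In particular each $t\in T_\eta$ is the image of the point $(t,2|t|)\in B(o,3|t|)$. Say that $g$ \emph{$n$-holds} $t\in T_\eta$ if $|t|\le n/10$ and $g$ fixes the point $(t,n/2)$ of $V_\eta$. Lemma~\ref{l:trap} gives:
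\begin{itemize}
\item[$(*)$] if $g$ fixes $[o,\eta(n)]$ and $n$-holds all $t$ with $|t|\le r$, where $r\le n/10$, then $g$ fixes $V_\eta\cap B(o,r)$.
\end{itemize}

\begin{claim}\label{c:transfer}
Let $\eta,\eta'$ be opposite, with perspectivity $t\mapsto t'$. There is $c\ge0$, equal to $0$ if $o\in P(\eta,\eta')$, such that $\big||t|-|t'|\big|\le c$ for all $t$ and the following holds for $n\ge100c$. If $g$ fixes $o$, $\eta(n)$ and $\eta'(n)$, and if $|t|,|t'|\le n/10$, then $g$ $n$-holds $t$ if and only if it $n$-holds $t'$.
\end{claim}

\begin{claimproof}
Write $P(\eta,\eta')=T\times\R$, $t_1=\pr_\eta(o)$ and $t_2=\pr_{\eta'}(o)$. Choose $c\ge d(t_1,t_2)$ such that, for $r\ge c$, the point $\eta(r)$ is within $c$ of $(t_1,r)$ on the line $t_1$, and $\eta'(r)$ is within $c$ of $(t_2,-r)$ on the line $t_2$. Then $g$ fixes $\{t_1\}\times[2c,n-c]$ and $\{t_2\}\times[-n+c,-2c]$. By Lemma~\ref{l:trap} and convexity, it fixes $\{t_1\}\times[-0.9n,0.9n]$. By the same lemma, if $g$ fixes one point of the line $t$, it fixes $\{t\}\times[-0.7n,0.7n]$.

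The point $(t,n/2)$ of $V_\eta$ lies in a sector based at $\eta(c)$ with $\eta$ at infinity, hence in $P(\eta,\eta')$. It lies on the line $t$, at height within $c$ of $n/2$. Likewise the point $(t',n/2)$ of $V_{\eta'}$ lies on this line at height within $c$ of $-n/2$. So $g$ fixes both points or neither.
\end{claimproof}

\begin{claim}\label{c:descent}
Every neighbourhood of a vertex $\eta^*$ contains some $\eta\in Z$ for which there is a finite set $Z_\eta\subseteq Z$, containing $\eta$, with the following property. For large $n$, every $g$ fixing $B(o,15)$ and all $\zeta(n)$, $\zeta\in Z_\eta$, fixes $V_\eta\cap B(o,n/20)$.
\end{claim}

\begin{claimproof}
For each vertex $x\in B(o,16)$, choose a closed chain $\eta^*=\eta_0,\eta_1,\dots,\eta_k=\eta^*$ of successively opposite vertices, and a point $y_x\in B(o,3)$, such that the associated projectivity $p_x$ satisfies
\begin{equation}\label{e:proj}
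p_x(\pr_{\eta_0}(x))=\pr_{\eta_0}(y_x).
\end{equation}
This is possible by the remark following Lemma~\ref{l:BM}.

Relation \eqref{e:proj} means that there are points $x_0\in[x,\eta_0)$, $x_1,\dots,x_{k-1}$ and $x_k\in[y_x,\eta_k)$ such that $x_{i-1}$ and $x_i$ lie on a line joining $\eta_{i-1}$ to $\eta_i$, for each $i$. With the points $x_i$ fixed, this is an open condition on the chain. Indeed, bounded parts of rays are locally constant, and two rays overlapping in an interval with opposite orientations form a line. We may thus move all these finitely many chains into $Z$, with a common base vertex $\eta$ close to $\eta^*$, while keeping \eqref{e:proj}. Let $Z_\eta$ be the set of their vertices.

Let $t\in T_\eta$ with $|t|\ge5$. The point of $[\pr_\eta(o),t]$ at distance $5$ from $\pr_\eta(o)$ is within $1$ of $\pr_\eta(x)$ for some vertex $x\in B(o,16)$. Hence
\[|p_x(t)|\le d(t,\pr_\eta(x))+3\le|t|-1 .\]
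Suppose also that $|t|\le n/20$. For $n$ large, the successive images of $t$ along the chain have norm at most $n/10$. By Claim~\ref{c:transfer}, $g$ then $n$-holds $t$ if it $n$-holds $p_x(t)$. When $|t|<5$, the element $g$ fixes $(t,2|t|)$ and $[o,\eta(n)]$, so it $n$-holds $t$ by Lemma~\ref{l:trap}. By induction $g$ $n$-holds every $t$ with $|t|\le n/20$, and $(*)$ concludes.
\end{claimproof}

Choose a finite set $Y$ of vertices as in Claim~\ref{c:descent}, such that each panel at $o$ begins a ray to an element of $Y$. Put $Z_0=\bigcup_{\eta\in Y}Z_\eta$, and let $g$ be as in the statement.

Suppose that $g$ fixes $\zeta(r)$, for some vertex $\zeta$ and some $r\le n/20$. There is $\eta\in Y$ opposite $\zeta$ with $o\in P(\eta,\zeta)$. As $g$ fixes $V_\eta\cap B(o,r)$, it $r$-holds every $t\in T_\eta$ with $|t|\le r/10$. By Claim~\ref{c:transfer} and $(*)$, it fixes $V_\zeta\cap B(o,r/10)$. In particular it fixes $\zeta'(r/10)$ for each neighbour $\zeta'$ of $\zeta$. Start from an element of $Y$ and recall that $\Delta^\infty$ has diameter $m$. We find that $g$ fixes $V_\zeta\cap B(o,\theta n)$ for all $\zeta$, with $\theta=10^{-m-1}/20$. The sets $V_\zeta$ cover $\Delta$.
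\end{proof}

Put $K_r=G_{B(o,r)}$.

\begin{lemma}\label{l:growth}
Assume \textup{(P)} and that $G$ is non-discrete. There is $\delta>0$ such that $[G_o:K_r]\ge e^{\delta r}$ for all large $r$.
\end{lemma}

\begin{proof}
By (P), the endpoints of the periodic walls through $o$ form a dense set of vertices. Let $Z_0$ be the finite subset given by Proposition~\ref{p:base}. For $\eta\in Z_0$ choose $g_\eta\in G$ translating such a wall towards $\eta$, and let $c=\max_\eta d(o,g_\eta o)$.

Suppose that $K_r=K_{r+c}$ for some $r\ge15$. Then $g_\eta^{\pm1}K_rg_\eta^{\mp1}=G_{B(g_\eta^{\pm1}o,\,r+c)}\le K_r$, so $g_\eta$ normalizes $K_r$. Hence $K_r$ fixes all points $g_\eta^ko$, and thus the ray $[o,\eta)$. Proposition~\ref{p:base} gives $K_r=1$, a contradiction. So $[K_r:K_{r+c}]\ge2$ for all $r\ge15$.
\end{proof}

\subsection{Random apartments}\label{s:random}

Let $\Sigma$ be the Coxeter complex of $\Delta$, with affine Weyl group $W$. Let $\mathcal A$ be the locally compact space of type-preserving isomorphisms $\phi$ from $\Sigma$ onto apartments of $\Delta$. An \textbf{embedding} of a set of chambers of $\Sigma$ is a map to the chambers of $\Delta$ preserving Weyl distances. Every embedding extends to an element of $\mathcal A$ \cite[Theorem~5.73]{AB}, and its extension to the convex hull is unique.

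Let $S\subseteq S'$ be non-empty finite convex sets of chambers. The number $N(S,S')$ of extensions to $S'$ of an embedding of $S$ does not depend on the embedding. To see this, it suffices to treat the case where $S'$ is the convex hull of $S\cup\{D\}$, with $D\notin S$ adjacent to some $C\in S$. All of $S$ lies on one side of the wall between $C$ and $D$. So $D$ can be sent to any chamber, other than the image of $C$, on the image of their common panel. The number of these chambers depends only on the type of the panel.

For adjacent chambers $C,C'\in S$ we have $N(\{C\},\{C,C'\})=N(\{C'\},\{C,C'\})$. So $N(\{C\},S)$ is independent of $C\in S$. There is therefore a measure $\mu$ on $\mathcal A$ giving mass $1/N(\{C\},S)$ to the set of extensions of each embedding of $S$. It has full support and is invariant under $G\times W$.

Assume for the rest of this section that $G$ has finite covolume. Fix a chamber $C_*$ of $\Sigma$ and representatives $D$ of the $G$-orbits of chambers of $\Delta$. Put
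\[f(\phi)=\sum_D\frac{\mathbf 1_{\phi(C_*)=D}}{\vol(G_D)},\qquad \bar\mu(B)=\int_Bf\,d\mu\]
for $G$-invariant Borel sets $B\subseteq\mathcal A$. We have $\int_Gf(g\phi)\,dg=1$ for all $\phi$. By Fubini's theorem and unimodularity, any non-negative function with this property defines the same $\bar\mu$. In particular the $W$-translates of $f$ do. Thus $\bar\mu$ is a finite $W$-invariant measure on the $G$-invariant Borel sets, and it vanishes on the same invariant sets as $\mu$.

\begin{lemma}\label{l:P}
Condition \textup{(P)} holds.
\end{lemma}

\begin{proof}
Write a given segment as $\sigma=\psi(\sigma_0)$ with $\psi\in\mathcal A$. Let $a\in W$ be a translation along the wall of $\sigma_0$, longer than $\sigma_0$. The set of $\phi$ whose restriction to $\sigma_0$ lies in $G\psi|_{\sigma_0}$ has positive measure. By Poincar\'e recurrence there are $\phi\in\mathcal A$, $k\ge1$ and $g\in G$ such that $\phi=\psi$ and $\phi a^k=g\psi$ on $\sigma_0$. Let $\tau$ be the segment from the start of $\sigma$ to the end of $g\sigma$. The union of the $g^j\tau$, $j\in\mathbf Z$, is a local geodesic, hence a periodic wall.
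\end{proof}

Fix a vertex $0\in\Sigma$ of the same type as $o$. The $2m$ half-walls of $\Sigma$ issuing from $0$ are called \textbf{basic rays}.

\begin{lemma}\label{l:free}
Suppose that $G$ is not Weyl-transitive. For almost every $\phi$ and every basic ray $\varrho$, the group $G_{\phi(\varrho)}$ is trivial.
\end{lemma}

\begin{proof}
We first show that, almost surely, $\phi(\varrho)$ contains an $R$-rigid segment for each integer $R$. Let $a\in W$ be a translation in the direction of $\varrho$, and let $C$ be a chamber of $\Sigma$ on the first panel of $\varrho$. Put $C_k=\phi(a^kC)$, and let $w$ be the Weyl distance from $C$ to $aC$. A line crosses each wall at most once, so $w^k$ has $k$ times the length of $w$. The embeddings of $\{C,aC,\dots,a^kC\}$ are thus exactly the sequences of chambers with successive Weyl distances $w$, and they all have the same mass. Given $C_0$, the sequence $(C_k)$ is therefore a Markov chain with $G$-invariant transition probabilities. It determines $\phi(\varrho)$.

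Let $\varepsilon(D)$ be the probability, given $C_0=D$, that $\phi(\varrho)$ contains an $R$-rigid segment. This function is $G$-invariant. It is also positive. Indeed, by Proposition~\ref{p:dich} and (P), the relevant panel of $D$ lies in a wall with $R$-rigid segments in both of its halves. This wall lies in an apartment with $D$, so the event is non-empty, and it is open.

The conditional probability of the event given $C_0,\dots,C_k$ is at least $\varepsilon(C_k)$. By Poincar\'e recurrence, almost surely $C_k\in GC_0$ for infinitely many $k$. So these conditional probabilities do not tend to $0$, and by L\'evy's zero--one law the event holds almost surely.

Now let $\phi$ have this property for all basic rays, and let $g\in G$ fix $\phi(\varrho)$, a ray with endpoint $\eta$. Then $g$ acts trivially on every ball of $T_\eta$, so it fixes all chambers at infinity containing $\eta$. As it fixes $\phi(0)$, it fixes the images of the two basic rays next to $\varrho$. Going around the apartment and applying Lemma~\ref{l:tits}, we see that $g$ is trivial on $\Delta^\infty$. Every point of $\Delta$ lies on a ray from $\phi(0)$, so $g=1$.
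\end{proof}

\begin{proof}[Proof of Theorem A$'$]
Suppose that $G$ is neither Weyl-transitive nor discrete. Let $a\in W$ be a translation in the direction of a basic ray. Put $x_k=\phi(a^k0)$ and
\[f_j(\phi)=\log\,[\,G_{[x_{-j},x_0]}:G_{[x_{-j},x_1]}\,]\qquad(j\ge0).\]
These functions are $G$-invariant and uniformly bounded. By Lemma~\ref{l:free}, for almost every $\phi$ the compact groups $G_{[x_{-j},x_0]}$ decrease to the trivial group, so they eventually fix $x_1$. Hence $\int f_j\,d\bar\mu\to0$. Since
\[\log|G_{x_0}\cdot x_k|=\sum_{j=0}^{k-1}f_j(\phi a^j)\]
and $\bar\mu$ is $a$-invariant, $\frac1k\log|G_{x_0}\cdot x_k|$ tends to $0$ in $L^1(\bar\mu)$.

The size of the $G_{x_0}$-orbit of a point of the ray is non-decreasing along the ray. We can thus pass to a sequence $n_i\to\infty$ of distances along which the convergence holds almost everywhere, for all basic rays at once. As $\mu$ has full support, the set $Z$ of vertices $\eta$ satisfying
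\[\log|G_o\cdot\eta(n_i)|=o(n_i)\]
is dense. With $Z_0$ and $\theta$ given by Proposition~\ref{p:base}, we obtain
\[\log[G_o:K_{\theta n_i}]\le\log[G_o:K_{15}]+\sum_{\eta\in Z_0}\log|G_o\cdot\eta(n_i)|=o(n_i).\]
This contradicts Lemma~\ref{l:growth}.
\end{proof}

\section{Groups without a fixed vertex at infinity}

Theorems~\ref{B} and~\ref{C} follow from the next statement, applied to $\Aut(\Delta)^+$.

\begin{thmB}
Let $G\le\Aut(\Delta)^+$ be closed and fix no vertex of $\Delta^\infty$. Suppose that $G$ is cocompact, or that $m=3$ and $G$ has full limit set. Then $G$ is Weyl-transitive or discrete.
\end{thmB}

Throughout this section $G$ satisfies these hypotheses and is non-discrete. In both cases it has full limit set. We will show that $G$ has a cocompact unimodular open subgroup.

\subsection{Dynamics at infinity}

The first lemma is a form of the $\pi$-convergence of \cite{PS}.

\begin{lemma}\label{l:pi}
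Let $g_n\in G$, and suppose that $g_n^{\pm1}o\to\alpha^\pm$, $\xi_n\to\xi$ and $g_n\xi_n\to\xi'$, where $\alpha^\pm,\xi_n,\xi,\xi'$ are boundary points. Then $\alpha^+$ and $\alpha^-$ have opposite types, and $\angle(\alpha^-,\xi)+\angle(\alpha^+,\xi')\le\pi$.
\end{lemma}

\begin{proof}
The directions of $[o,g_no]$ and $[o,g_n^{-1}o]$ have opposite types, whence the first assertion. For $x,z\in\Delta$, the triangle with vertices $x$, $g_n^{-1}z$ and $\xi_n$ gives
\[\angle_x(g_n^{-1}z,\xi_n)+\angle_z(g_nx,g_n\xi_n)\le\pi.\]
Angles at a fixed point are continuous \cite[II.9.2]{BH}. Let $n\to\infty$ and take the supremum over $x$ and $z$.
\end{proof}

\begin{lemma}\label{l:min}
Every $G$-orbit of chambers of $\Delta^\infty$ is dense. Hence so is every orbit in the set of boundary points of a given type.
\end{lemma}

\begin{proof}
We begin with vertices. Let $Y$ be a non-empty closed invariant set of vertices of one type, and let $\dist$ be the graph distance in $\Delta^\infty$. Put $\rho(v)=\max_{y\in Y}\dist(v,y)$, and let $v$ be a vertex at which $\rho$ takes its minimum $r$. By parity, $r\le m-1$, and $\rho\ge r+1$ on the vertices of the other type than $v$.

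Let $x$ be any vertex whose opposites have that other type. Applying Lemma~\ref{l:pi} with $\alpha^+=x$, we get
\begin{equation}\label{e:near}
\dist(x,Y)\le m-1-r.
\end{equation}
If $r=m-1$, this says that $Y$ contains all vertices of its type, as desired.

Suppose that $r\le m-2$. Given $y$ at distance $r$ from $v$, extend the path from $v$ to $y$ to a vertex $x$ at distance $m-1$ from $v$. Then \eqref{e:near} applies to $x$. Since the geodesic from $v$ to $x$ is unique and $\rho(v)=r$, it forces $y\in Y$. So $Y$ contains the sphere of radius $r$ around $v$. Now let $v'\neq v$. By thickness, there is a non-backtracking path of length $r$ from $v$ which moves away from $v'$ at each step, except when it is at distance $m$ from $v'$. Its endpoint is at distance at least $\min(r+1,m-1)>r$ from $v'$. So $v$ is the only vertex minimizing $\rho$, and $G$ fixes it. This is excluded.

Next, any finitely many chambers of $\Delta^\infty$ have a common opposite. Indeed, panels are infinite, so a chamber not opposite all of them has a neighbour with a larger sum of gallery distances to them.

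Let $\Lambda$ be a minimal non-empty closed invariant set of chambers. We claim that it contains a chamber opposite any given chamber $\{v_1,v_2\}$. Otherwise $\Lambda=\Lambda_1\cup\Lambda_2$, where $\Lambda_i$ is the closed subset of chambers with no vertex opposite $v_i$. Some $\Lambda_i$ has non-empty interior in $\Lambda$, so finitely many translates $g\Lambda_i$ cover $\Lambda$. The corresponding vertices $gv_i$ have a common opposite. By the first part it lies in a chamber of $\Lambda$, a contradiction.

Finally, let $\alpha^+$ be the midpoint of any chamber, and choose $g_n$ with $g_n^{\pm1}o\to\alpha^\pm$. Let $\xi$ be the midpoint of a chamber of $\Lambda$ opposite $\alpha^-$. Then $g_n\xi\to\alpha^+$ by Lemma~\ref{l:pi}. So $\Lambda$ contains every chamber.
\end{proof}

\begin{lemma}\label{l:reg}
Some $a\in G$ acts on an apartment $A$ as a translation parallel to no wall.
\end{lemma}

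\begin{proof}
Choose $g_n$ such that $g_n^{\pm1}o$ converge to midpoints of chambers. By Lemma~\ref{l:min}, after multiplying the $g_n$ on the left by a fixed element, these two chambers are opposite. Let $x$ be a special vertex of the apartment they span, and let $a=g_n$ with $n$ large. The geodesics $[x,ax]$ and $[x,a^{-1}x]$ leave $x$ through the interiors of opposite chambers of the link. Their directions have opposite types, so they make an angle $\pi$. Thus $\bigcup_ka^k[x,ax]$ is a geodesic line of regular direction. It lies in a unique apartment, which $a$ preserves and translates.
\end{proof}

We call the chambers containing the forward and backward endpoints of this axis the \textbf{attracting} and \textbf{repelling} chambers of $a$.

\subsection{Constructing elations}

Let $b_\xi$ be the Busemann function of a boundary point $\xi$, vanishing at $o$. The \textbf{horoball} with centre $\xi$ and \textbf{level} $r$ is $h=\{b_\xi\le r\}$. Suppose that $h$ is a subcomplex. It then meets each apartment with $\xi$ at infinity in a half-apartment. So $\xi$ is a vertex if $m$ is even, and the midpoint of a chamber if $m=3$. Each panel of $\partial h$ lies in exactly one chamber of $h$, and we call its other chambers \textbf{outer}.

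For a prime $p$, we call a horoball $h$ \textbf{$p$-active} if it is a subcomplex and some $u\in G_h$ permutes the outer chambers of every panel of $\partial h$ in cycles of length $p$. This property is $G$-invariant. It also passes to limits when centres and levels converge: by local finiteness, the subcomplexes eventually agree on each ball, and a subsequence of the elements $u$ converges.

We use the following theorem of Bux and Wortman \cite{BW}: horospheres in a thick irreducible affine building of dimension $n$ are $(n-2)$-connected. In particular $\partial h$ is connected.

\begin{lemma}\label{l:active}
Suppose that $u_n\in G$ fixes the ball $B(y_n,d(x_n,y_n))$ and moves a chamber containing $x_n$. If $(x_n)$ is bounded and $y_n$ tends to a boundary point $\xi$, then some horoball centred at $\xi$ is $p$-active for some $p$.
\end{lemma}

\begin{proof}
After extraction, $x_n\to x$, the moved chamber $D$ is constant, and $u_n\to u\in G$. Then $u$ moves $D$ and fixes the horoball $h$ centred at $\xi$ with $x\in\partial h$. Let $A$ be an apartment containing $D$, with a chamber $c\ni\xi$ at infinity. The fixed set of $u$ in $A$ is a convex subcomplex which contains the half-plane $h\cap A$ and does not have $x$ in its interior. So it equals $h\cap A$. As $h$ is the preimage of $h\cap A$ under the retraction onto $A$ centred at $c$, it is a subcomplex.

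Let $g\in G_h$ and let $v$ be a vertex of $\partial h$. The link of $v$ is a generalized $k$-gon, in which $g$ fixes the ball of radius $\pi/2$ around the direction $\xi_v$ of $\xi$. The panels of $\partial h$ at $v$ are the points $e$ of the link at distance $\pi/2$ from $\xi_v$.
\begin{itemize}
\item Suppose that $k\ge3$ and that $g$ fixes an outer chamber of $e$. This chamber and a half-apartment of the link with centre $\xi_v$ and endpoint $e$ lie in a unique apartment, which $g$ fixes. That half-apartment contains a chamber with both vertices in its interior, and $g$ fixes all chambers adjacent to it. By Lemma~\ref{l:tits}, $g$ is trivial on the link.
\item Suppose that $k=2$ and that $g$ fixes all chambers of $e$. The link is complete bipartite, $\xi_v$ and $e$ are adjacent vertices of it, and $g$ fixes all neighbours of both. Again $g$ is trivial on the link.
\end{itemize}
Every panel has an endpoint with $k\ge3$, since a chamber has at most one right angle. As $\partial h$ is connected, it follows that $g$ either fixes no outer chamber, or is trivial on the links of all vertices of $\partial h$.

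The element $u$ is of the first kind, because $D$ has a vertex in $\partial h$. Applying the alternative to the powers of $u$, we see that all cycles of $u$ on outer chambers have the same length $N\ge2$. For a prime $p$ dividing $N$, the element $u^{N/p}$ shows that $h$ is $p$-active.
\end{proof}

\begin{proposition}\label{p:synd}
There are a prime $p$, a constant $L$ and a type of boundary points with the following property. For every $\xi$ in the set $\Xi$ of points of that type, every closed interval of length $L$ contains the level of a $p$-active horoball centred at $\xi$.
\end{proposition}

\begin{proof}
For given $p$ and $L$, the points with this property form a closed invariant subset of the points of each type. By Lemma~\ref{l:min} it suffices to find one such point. For this it is enough to find $a$ as in Lemma~\ref{l:reg}, and a $p$-active horoball centred in the attracting or repelling chamber of $a$. Indeed, $a$ then fixes the centre and shifts levels by a non-zero constant.

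\medskip\noindent\emph{Case 1: $G$ is cocompact.} Take non-trivial $u_n\in G$ tending to $1$. Let $x_n$ be a point closest to $o$ in the union of the chambers moved by $u_n$. Translating the $x_n$ into a bounded set and applying Lemma~\ref{l:active}, we obtain a $p$-active horoball. Let $\Xi$ be the set of points of the type of its centre. By cocompactness, this horoball has translates $h_n\supseteq B(o,n)$. We may assume that their centres $\xi_n$ converge to some $\xi$.

Let $a$ be as in Lemma~\ref{l:reg}, with axis from $\alpha^-$ to $\alpha^+$. Let $\xi^-$ and $\xi^+$ be the points of $\Xi$ in its repelling and attracting chambers. Put $\beta=\angle(\alpha^-,\xi^-)=\angle(\alpha^+,\xi^+)$. Then $\beta<\pi/m$, and $\beta<\pi/6$ if $m=3$. In both cases $\xi^+$ is the only point of $\Xi$ within $\beta$ of $\alpha^+$.

By Lemma~\ref{l:min}, after translating all $h_n$ by one element and discarding finitely many, we may assume that $\xi$ and all $\xi_n$ are opposite $\xi^-$. Then $\angle(\xi_n,\alpha^-)\ge\pi-\beta>\pi/2$, so $a^{-k}o\notin h_n$ for some $k\ge0$. Let $k_n$ be the least such $k$; it tends to infinity. The boundary of $a^{k_n}h_n$ passes within $d(o,ao)$ of $o$. So a subsequence of these horoballs converges to a $p$-active horoball. By Lemma~\ref{l:pi} its centre is within $\beta$ of $\alpha^+$, hence equals $\xi^+$.

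\medskip\noindent\emph{Case 2: $m=3$.} For a chamber $c$ at infinity, denote by $c(i,j)$, with $i,j\ge0$, the vertices of the sector from $o$ to $c$. The graph distance from $o$ to $c(i,j)$ is $i+j$. For infinitely many $n\ge1$, some $u_n\in G$ fixes all vertices within graph distance $n$ of $o$, but not all those at distance $n+1$. By Lemma~\ref{l:trap}, $u_n$ fixes either all or none of the $c(i,j)$ with $i,j\ge1$ and $i+j=n+1$. If it fixes none, we call $c$ \emph{$n$-moved}.

Some chamber is $n$-moved (compare \cite[Lemma~3.2]{Ra2}). Otherwise $u_n$ would also fix each $c(n+1,0)$. Indeed, in the link of $c(n,0)$ this vertex is the only common neighbour of $c(n,1)$ and $c'(n,1)$, where the sector of $c'$ has the same first boundary ray and a different initial chamber. In the same way $u_n$ would fix each $c(0,n+1)$, contrary to its choice.

Call two chambers at infinity \emph{linked} if they are adjacent and their sectors at $o$ have the same initial chamber. These sectors then share the strip along their common ray. So one chamber is $n$-moved if and only if the other is.

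The equivalence relation generated by linking has open classes. To see this, view a chamber as a flag $(Q,\ell)$ of the compact projective plane $\Delta^\infty$. Choose a point $Q_1\neq Q$ on $\ell$ and a line $\ell_1\ne\ell$ through $Q_1$, whose rays from $o$ begin with the same panels as those of $Q$ and $\ell$ respectively. If $(Q',\ell')$ is close to $(Q,\ell)$, then $Q_2=\ell'\cap\ell_1$ is close to $Q_1$. Consecutive flags in the list
\[(Q,\ell),\ (Q_1,\ell),\ (Q_1,\ell_1),\ (Q_2,\ell_1),\ (Q_2,\ell'),\ (Q',\ell')\]
are then equal or linked.

By compactness there are finitely many classes. So one open class consists of $n$-moved chambers for infinitely many $n$, and we keep only these $n$. By Lemma~\ref{l:min}, after conjugating the element $a$ of Lemma~\ref{l:reg}, its attracting chamber $c$ lies in this class.

The apartment $A$ of $a$ contains a subsector of the sector from $o$ to $c$. For large $n$, choose $k_n$ and $x_n=c(i_n,j_n)\in A$ with $i_n+j_n=n$, such that $a^{-k_n}x_n$ is bounded. Both $i_n$ and $j_n$ tend to infinity. Let $l_n\to\infty$ so slowly that $y_n=c(i_n-l_n,j_n-l_n)$ lies in $A$. The element $u_n$ fixes all vertices within graph distance $2l_n$ of $y_n$. In each apartment through $y_n$, these span a regular hexagon of inradius $d(x_n,y_n)$. So $u_n$ fixes $B(y_n,d(x_n,y_n))$, and it moves the neighbour $c(i_n+1,j_n)$ of $x_n$. The points $a^{-k_n}y_n$ converge to the midpoint of the repelling chamber of $a$. Lemma~\ref{l:active}, applied to the elements $a^{-k_n}u_na^{k_n}$, gives the required horoball.
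\end{proof}

\subsection{From elations to finite covolume}

\begin{proposition}\label{p:fold}
The subgroup $H$ generated by the vertex stabilizers of $G$ is cocompact on $\Delta$.
\end{proposition}

\begin{proof}
Let $p$, $L$ and $\Xi$ be as in Proposition~\ref{p:synd}. Let $\gamma$ be a wall such that the ends of $T_\gamma\times\{0\}$ belong to $\Xi$. Let $M$ be the group of elements of $H$ which preserve $P(\gamma)$ and act trivially on its factor $\R$. Call an oriented edge $(v,w)$ of $T_\gamma$ \emph{active} if some element of $M$ fixes $v$ and $w$ and permutes the other neighbours of $v$ in $p$-cycles.

A horoball centred at an end of $T_\gamma\times\{0\}$ meets $P(\gamma)$ in the product of a horoball of $T_\gamma$ with $\R$. Its pointwise stabilizer in $G$ thus lies in $M$. By Proposition~\ref{p:synd} there is an integer $N$, independent of $\gamma$, such that every geodesic path $v_0,\dots,v_N$ in $T_\gamma$ contains an active edge $(v_i,v_{i+1})$.

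Consider a geodesic path $v_0,\dots,v_{2N}$. There are indices $0<i\le j<2N$ such that $(v_i,v_{i-1})$ and $(v_j,v_{j+1})$ are active. Choose them with $j-i$ minimal, and suppose that $i<j$. Then no edge of the path $\omega=(v_i,\dots,v_j)$ is active, in either orientation. Each endpoint of $\omega$ is fixed by an element of $M$ which moves the adjacent edge of $\omega$. So $M$-translates of $\omega$ can be concatenated into arbitrarily long geodesic paths with no active edge, a contradiction. Hence $i=j$.

We now count as in \cite{Gl}. The orbit of $v_{i+1}$ under the stabilizer of $v_i$ in $M$ has size congruent to $1$ modulo $p$, because $(v_i,v_{i+1})$ is active. If it did not contain $v_{i-1}$, its size would be divisible by $p$, because $(v_i,v_{i-1})$ is active. So some element of $M$ fixes $v_i$ and maps $v_{i+1}$ to $v_{i-1}$. Consequently, if $t_0$ is a vertex of $T_\gamma$ and $d(t_0,t)>2N$, then some element of $M$ brings $t$ strictly closer to $t_0$.

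Finally, let $x$ be a vertex of $\Delta$ which is closest to $o$ in its $H$-orbit, and let $A$ be an apartment containing $o$ and $x$. At least two non-parallel walls $\gamma$ of $A$ through $o$ are as above. By the previous paragraph, $x$ is within $2N$ of each of them. So $d(o,x)$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem B$'$]
The group $H$ is open in $G$, hence closed and non-discrete. It is generated by compact subgroups, hence unimodular. By Proposition~\ref{p:fold} it has finite covolume. So $H$ is Weyl-transitive by Theorem~A$'$, and so is $G$.
\end{proof}

\section{Lattices}

\begin{proof}[Proof of Theorem~\ref{A}]
In view of Theorem~A$'$, it only remains to check that $G=\Aut(\Delta)^+$ has finite covolume when $\Delta$ has a lattice $\Gamma$. We may assume that $\Gamma\le G$. For each chamber $C$,
\[\frac{\vol(\Gamma\backslash G)}{\vol(G_C)}=\sum_{D\in\Gamma\backslash GC}\frac1{|\Gamma_D|}<\infty .\]
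So $\Gamma$ is a lattice in the locally compact group $G$, which is therefore unimodular. Summing over the $G$-orbits of chambers shows that $G$ has finite covolume.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
By Theorem~\ref{A}, $\Aut(\Delta)$ is discrete. The formula above then shows that $\Gamma$ has finite index in it. Now suppose that $\Gamma$ is cocompact and quasi-isometric to a cocompact lattice $\Gamma'$ of a building $\Delta'$. Then $\Delta$ and $\Delta'$ are quasi-isometric. By Kramer and Weiss \cite{KW}, quasi-isometric thick irreducible affine buildings of dimension at least $2$ are isometric up to scaling, hence isomorphic. So $\Gamma'$ is also isomorphic to a subgroup of finite index in $\Aut(\Delta)$.
\end{proof}

\begin{thebibliography}{VMVS}

\bibitem[AB]{AB} P.~Abramenko and K.~S.~Brown, \emph{Buildings: theory and applications}, Graduate Texts in Mathematics 248, Springer, 2008.

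\bibitem[BCL]{BCL} U.~Bader, P.-E.~Caprace and J.~L\'ecureux, \emph{On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow}, J. Amer. Math. Soc. 32 (2019), 491--562.

\bibitem[BH]{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BM]{BM} M.~Burger and S.~Mozes, \emph{Groups acting on trees: from local to global structure}, Publ. Math. IH\'ES 92 (2000), 113--150.

\bibitem[BW]{BW} K.-U.~Bux and K.~Wortman, \emph{Connectivity properties of horospheres in Euclidean buildings and applications to finiteness properties of discrete groups}, Invent. Math. 185 (2011), 395--419.

\bibitem[CM]{CM} P.-E.~Caprace and N.~Monod, \emph{An indiscrete Bieberbach theorem: from amenable CAT(0) groups to Tits buildings}, J. \'Ec. polytech. Math. 2 (2015), 333--383.

\bibitem[Gl]{Gl} A.~M.~Gleason, \emph{Finite Fano planes}, Amer. J. Math. 78 (1956), 797--807.

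\bibitem[Kn]{Kn} N.~Knarr, \emph{Projectivities of generalized polygons}, Ars Combin. 25B (1988), 265--275.

\bibitem[KW]{KW} L.~Kramer and R.~M.~Weiss, \emph{Coarse equivalences of Euclidean buildings}, Adv. Math. 253 (2014), 1--49.

\bibitem[LW]{LW} J.~L\'ecureux and S.~Witzel, \emph{The normal subgroup theorem for lattices on two-dimensional Euclidean buildings}, arXiv:2605.06163.

\bibitem[PS]{PS} P.~Papasoglu and E.~Swenson, \emph{Boundaries and JSJ decompositions of CAT(0)-groups}, Geom. Funct. Anal. 19 (2009), 558--590.

\bibitem[Ra1]{Ra1} N.~Radu, \emph{A topological characterization of the Moufang property for compact polygons}, arXiv:1411.6911.

\bibitem[Ra2]{Ra2} N.~Radu, \emph{A homogeneous $\tilde A_2$-building with a non-discrete automorphism group is Bruhat--Tits}, arXiv:1703.10495.

\bibitem[Ti]{Ti} J.~Tits, \emph{Buildings of spherical type and finite BN-pairs}, Lecture Notes in Mathematics 386, Springer, 1974.

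\bibitem[VM]{VM} H.~Van Maldeghem, \emph{Automorphisms of nonclassical triangle buildings}, Bull. Soc. Math. Belg. S\'er. B 42 (1990), 201--237.

\bibitem[VMVS]{VMVS} H.~Van Maldeghem and K.~Van Steen, \emph{Characterizations by automorphism group of some rank 3 buildings, I and II}, Geom. Dedicata 73 (1998) and 74 (1999).

\bibitem[We]{We} R.~M.~Weiss, \emph{The structure of affine buildings}, Annals of Mathematics Studies 168, Princeton University Press, 2009.

\end{thebibliography}

\end{document}
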